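\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}

\title{Ex-Post Equilibrium Beyond VCG Mechanisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take an auction of $m$ goods to $n$ bidders with subadditive valuations, in which only polynomial communication is available. The best known deterministic mechanisms with an ex-post equilibrium apply VCG to a restricted set of allocations. Every mechanism of this kind loses a factor of nearly $\sqrt m$ in welfare, already with $\sqrt m$ submodular bidders.

This paper shows that other mechanisms do polynomially better. We construct a deterministic mechanism, with polynomial communication, whose ex-post equilibrium loses a factor of $O((nm)^{2/7}\log^{3/2}m)$ on every profile of valuations. For $n=\sqrt m$ the loss is $m^{3/7}$, up to logarithmic factors. The bound improves on the state of the art whenever $m^{2/5+\epsilon}\le n\le m^{3/4-\epsilon}$. It gives no improvement for $n\ge m^{3/4}$.

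The work continues the study of efficiency against communication in ex-post equilibrium by Holzman et al.\ \cite{HKMT} and Rozen and Smorodinsky \cite{RS}, and it passes the limit that Qiu and Weinberg \cite{QW} proved for VCG-based mechanisms.
\end{abstract}

\section{Introduction}

The Vickrey--Clarke--Groves (VCG) mechanism makes it optimal for each agent to report her valuation, and then selects a socially optimal alternative. In a combinatorial auction a report consists of exponentially many numbers, and no protocol finds the optimum with much less \cite{NS}. A designer with limited communication must therefore give up some welfare. The question is how much.

The standard remedy is to fix a set of allocations in advance and to run VCG on that set only. The resulting mechanisms are called \emph{maximal in range} \cite{NR}. Holzman, Kfir-Dahav, Monderer and Tennenholtz \cite{HKMT}, Holzman and Monderer \cite{HM}, and Rozen and Smorodinsky \cite{RS} show that such restrictions also arise without being imposed, as ex-post equilibria of the unrestricted VCG mechanism. The main example for subadditive bidders is due to Dobzinski, Nisan and Schapira \cite{DNS}.

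\begin{example}\label{exDNS}
Call an allocation \emph{simple} if it gives everything to one bidder, or gives each bidder at most one good. VCG on the simple allocations needs only $m+1$ numbers from each bidder, and it loses a factor of at most $\min\{n,2\sqrt m\}$. The loss is $\sqrt m$ when each of $\sqrt m$ bidders values her own $\sqrt m$ goods additively, at $1$ each.
\end{example}

Qiu and Weinberg \cite{QW} improved the factor to $O(\sqrt{m/\log m})$. They also proved that no maximal-in-range mechanism with polynomial communication does much better. Their bound remains the best known for \emph{all} deterministic mechanisms with an ex-post equilibrium, even for submodular bidders (see \cite{Qiu}). In contrast, a factor of $2$ is possible if incentives are ignored \cite{Feige}. Whether maximal-in-range mechanisms are optimal among deterministic ones is a central open question, and it has been conjectured that they are (see \cite{QW,RTWZ}).

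Randomized mechanisms do far better. They lose $O((\log\log m)^3)$ for subadditive bidders \cite{AKS} and $O(\log\log m)$ for XOS bidders \cite{RuS}. Following \cite{DNS06}, they toss a coin between an auction for a single large bundle and a sale at posted prices. The next example shows why it is hard to hold both at once.

\begin{example}\label{exdecline}
A good $z$ is sold by a second-price auction. The other goods are offered at low posted prices to one bidder after another. Two unit-demand bidders value $z$ at $T$ and $T+1$, and each can obtain a surplus of $2$ from a cheap good instead. The higher bidder faces the price $T$ and prefers the cheap good. So $z$ is unsold, however large $T$ is. One might let them bid net of their surplus from the cheap goods. But the earlier bidder can then manipulate her price for $z$, because her choice of a cheap good affects the surplus of the later one.
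\end{example}

In this paper we overcome this difficulty and obtain a deterministic mechanism that loses $O((nm)^{2/7}\log^{3/2}m)$. To our knowledge it is the first deterministic mechanism for subadditive, XOS or submodular bidders whose worst-case guarantee beats every maximal-in-range mechanism. It refutes the conjecture for auctions with about $\sqrt m$ bidders. It does not settle the version in which the number of bidders is unrestricted.

The construction has two main ideas. First, bidders are grouped into teams, and each team uses Example \ref{exDNS} internally to act as a single buyer. Second, a system of entry fees lets the teams take part in an auction and in a posted-price sale at the same time, without the loss of Example \ref{exdecline}. Two ingredients come from earlier work. The bound on simple allocations is that of \cite{DNS}. Prices that rise as goods are sold, scaled by the largest value of other bidders, were used by Bartal, Gonen and Nisan \cite{BGN} for auctions with several copies of each good.

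A related line of work proves lower bounds. For ex-post equilibrium, constant factors are known for two or three bidders \cite{AKSW,RTWZ}, through the study of menus initiated in \cite{Dob}. Polynomial lower bounds are known when the prescribed strategies must be dominant in the protocol \cite{DRV,Qiu}, and when only value queries are allowed \cite{DV}.

Section 2 presents the model. Section 3 states the main theorem and describes the mechanism, and Section 4 bounds its efficiency loss. Section 5 compares it with maximal-in-range mechanisms. The longer proofs are in the appendix.

\section{Model}

There are $n$ bidders and a set $M$ of $m\ge2$ goods. Bidder $i$ has a valuation $v_i$ on the subsets of $M$, with nonnegative integer values of at most $b$ bits. It is monotone, has $v_i(\emptyset)=0$, and is \emph{subadditive}:
\[
v_i(S\cup T)\le v_i(S)+v_i(T).
\]
Submodular and XOS valuations are special cases. Utility is value minus payment. An allocation gives disjoint bundles to the bidders, and its \emph{welfare} is the sum of their values. We write $\OPT$ for the maximal welfare. Logarithms are to base $2$.

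\subsection{Ex-Post Equilibrium}

A \emph{mechanism} is a deterministic protocol in which bidders write messages on a public board. The final contents of the board determine an allocation and payments. The mechanism prescribes a strategy for each valuation. At each point a bidder may only send a message that is prescribed there for some valuation. Communication is \emph{polynomial} if the number of bits written is polynomial in $n$, $m$ and $b$.

\begin{definition}
The prescribed strategies form an \emph{ex-post equilibrium} if, at every profile of valuations, no bidder gains by deviating while the others follow their strategies. The \emph{efficiency loss} is the largest ratio, over all profiles, between $\OPT$ and the equilibrium welfare.
\end{definition}

Such mechanisms are also called deterministic truthful mechanisms. A mechanism is \emph{individually rational} if equilibrium utilities are nonnegative.

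\section{Results}

\begin{thm}\label{main}
For all $n$ and $m$ there is a deterministic mechanism for subadditive bidders, with polynomial communication, whose prescribed strategies form an ex-post equilibrium with efficiency loss
\[
O\big((nm)^{2/7}\log^{3/2}m\big).
\]
It is individually rational, payments are nonnegative, and each bidder speaks only once.
\end{thm}

The mechanism has three positive integer parameters: a team size $\beta$, a bundle size $Q$, and a power of two $K$ with $2\le K\le m$.

\subsection{Teams}

Divide the bidders into fixed \emph{teams} of at most $\beta$ members, and add three empty teams. Number the teams $1,\dots,G$, where $G=\lceil n/\beta\rceil+3$. The words ``before'', ``after'', ``first'' and ``last'' refer to this numbering. Put
\[
D=\beta GK,\qquad \Lambda=\log(DQ).
\]

Let $w_g(S)$ be the largest welfare of a simple allocation of goods from $S$ among the members of team $g$. Then $w_g$ is monotone and subadditive, and $w_g\ge v_i$ for each member $i$.

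Each team will face a \emph{menu} of bundles with prices, which includes the empty bundle at price $0$. It takes an option that maximizes $w_g(S)$ minus the price, and divides $S$ by a best simple allocation. Let $U_g$ be this maximum. Let $U_g^{-i}$ be the maximum over the same menu when $v_i$ is replaced by zero. If member $i$ receives $S_i$, she pays
\[
U_g^{-i}-\big(U_g-v_i(S_i)\big).
\]
These are the Clarke payments within the team.

\begin{prp}\label{teams}
Suppose that each team's menu depends only on the valuations in the other teams. Then no bidder gains by misreporting her valuation, and all payments and truthful utilities are nonnegative.
\end{prp}

\begin{proof}
Whatever $i$ reports, her utility is the true value of the chosen simple allocation to her team, minus the price of the option, minus $U_g^{-i}$. She affects neither the menu nor $U_g^{-i}$, so a truthful report maximizes her utility. The remaining claims follow from $U_g-v_i(S_i)\le U_g^{-i}\le U_g$.
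\end{proof}

It remains to design menus from which the teams choose disjoint bundles of high value.

\subsection{Reservations}

Partition $M$ into $K$ fixed nonempty \emph{regions} of at most $\lceil m/K\rceil$ goods each. Place the regions at the leaves of a complete binary tree. A \emph{zone} is the union of the regions below a node. A zone \emph{avoids} a set $H$ of regions if it contains none of them.

Team $g$ orders the regions by decreasing $w_g$, with ties broken in a fixed way. Its top two regions are $Y_g$, its \emph{favorite}, and $Y'_g$. Let $V_g=w_g(Y_g)$. The \emph{level} of $g$ is $\ell_g=\lfloor\log V_g\rfloor$, or $-2$ if $V_g=0$.

Let $\varphi(s)=s\lfloor\log s\rfloor$, with $\varphi(0)=0$. The following objects are defined for $g=1,\dots,G$ in turn. Empty sums and maxima are $0$.

\begin{enumerate}
\item The reservation of a team $j<g$ has \emph{expired} at $g$ if some team $i<g$, with $i\ne j$, has $2^{\ell_i}/D>u_j(\emptyset)$. The set $F_g$ of \emph{available} goods consists of the goods in no unexpired reservation of a team before $g$.

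\item The unit price is $p_g=A_g/Q$, where
\[
A_g=\max_{j<g}V_j+\min_{|H|\le80}\ \sum_{j<g}u_j(H).
\]

\item For each zone $Z$, choose by a fixed rule a bundle $B_g(Z)$ that maximizes
\[
w_g(S)-p_g\varphi(|S|)\qquad\text{over } S\subseteq Z\cap F_g,\ |S|\le Q.
\]
Let $s_g(Z)\ge0$ be the maximum.

\item For a set $H$ of regions, let $u_g(H)$ be the largest $s_g(Z)$ over the zones that avoid $H$. If there is such a zone, let $Z_g(H)$ be the first maximizer in a fixed order of the zones.

\item The \emph{reservation} of $g$ is the union of the bundles $B_g(Z_g(H))$ over all $H$ with $|H|\le5$.
\end{enumerate}

Nothing is allocated at this stage. Note that $u_g(H)$ can only decrease as $H$ grows, and that $F_g$ and $p_g$ depend only on the teams before $g$.

\subsection{Menus}

\emph{Rank} the teams by decreasing level, placing the later team higher in a tie. The first, second and third \emph{rivals} of $g$ are the three highest-ranked teams other than $g$. In describing the menu of $g$, we write $a$ for its first rival and $\lambda_1\ge\lambda_2\ge\lambda_3$ for the levels of its rivals.

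Team $g$ may take nothing, take a \emph{prize}, or buy on the \emph{market}.

A prize is any one whole region. Its price depends on the \emph{type} of $g$, as follows.

\begin{center}
\small
\begin{tabular}{c|l|l}
type & condition & price of a prize\\ \hline
0 & $a$ is after $g$, $\lambda_1\ge\lambda_2+2$, & $2^{\lambda_1+1}$ for $Y_a$,\\
 & and $\lambda_2\le\lambda_3+1$ & $2^{\lambda_1}$ for any other region\\ \hline
1 & $a$ is after $g$, and $\lambda_1\le\lambda_2+1$ & $2^{\lambda_1+2}$\\ \hline
2 & $g$ is not of type 0, 1 or 3 & $2^{\lambda_1+1}$\\ \hline
3 & no team after $g$ has & $2^{\lambda_1-1}$ if $\lambda_2\ge\lambda_1-2$ or $a$ yields to $g$,\\
 & level at least $\lambda_1-1$ & $2^{\lambda_1}$ otherwise
\end{tabular}
\end{center}

Yielding is defined below.

On the market, $g$ may buy any $S\subseteq F_g$ with $|S|\le Q$ that lies in a zone avoiding its set of \emph{holes} $H_g$. The price is $f_g+p_g\varphi(|S|)$, where $f_g$ is an \emph{entry fee}.

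\begin{itemize}
\item If $g$ has type 0, then $H_g=\{Y_a\}$ and $f_g=2^{\lambda_1}/D$.

\item If $g$ has type $k\ge1$, then $H_g$ consists of the top two regions of its first rival, the top two regions of its second rival, and the favorite region of the last team other than $g$ with level at least $\lambda_1-1$. The fee is
\[
f_g=\max\big\{2^{\lambda_1}/D,\ 20^k2^{\lambda_1}-R_g\big\},
\qquad
R_g=\min_{|H|\le20k}\sum_{\substack{j<g\\ j\text{ not a rival of }g}}u_j(H).
\]
\end{itemize}

Ties among options are broken in favor of prizes, in the team's own order of the regions. The market comes next and the empty bundle last. A team that buys on the market takes $B_g(Z_g(H_g))$, which is part of its reservation because $|H_g|\le5$.

\begin{definition}\label{yield}
Let $g$ have type 3 and $\lambda_2\le\lambda_1-3$. Then $a$ is before $g$. Consider the situation in which $g$ has level $\lambda_1-1$ and favorite region $Y_a$, and all other teams are unchanged. We say that $a$ \emph{yields to} $g$ if, in that situation, $a$ has type 0 and does not take the prize $Y_a$.
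\end{definition}

This is well defined. A menu of type 0 does not refer to yielding, and it depends on a later team only through that team's level and favorite region. In particular, whether $a$ yields does not depend on the valuations in team $g$.

The types answer Example \ref{exdecline}. Suppose that the team meant to win a prize turns it down for a cheap purchase. Then either its fee was high, or the teams before it have accumulated a large potential surplus. The prices are arranged so that those teams then have a lower type, and hence lower fees, and they realize much of this surplus. This argument needs a lowest type. A team of type 0 pays almost no fee, but its decision can be predicted exactly by its first rival, which takes over the prize.

\begin{thm}\label{equilibrium}
The teams choose disjoint bundles. The mechanism can be run with polynomial communication, with each bidder speaking once. The prescribed strategies form an individually rational ex-post equilibrium with nonnegative payments.
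\end{thm}

\section{Efficiency}

Fix a profile of valuations, not all zero. Let $W$ be the equilibrium welfare and let $V=\max_gV_g$. The analysis rests on three facts, which are proved in the appendix. All implied constants are absolute.

The first says that the welfare is comparable to the best prize.

\begin{prp}\label{prize}
$W\ge V/4$.
\end{prp}

The second says that it is also comparable to the total surplus of the market, outside a few regions.

\begin{prp}\label{market}
There is a set $H_0$ of at most $80$ regions with $\sum_gu_g(H_0)=O(W)$. Consequently $A_g=O(W)$ for every $g$.
\end{prp}

The third says that few goods are tied up by reservations. Let $g_1$ be the first team with $V_{g_1}\ge V/D$.

\begin{prp}\label{blocked}
Team $g_1$ has $|M\setminus F_{g_1}|=O(\Lambda GQ)$. There are a set $\mathcal H$ of $O(\Lambda)$ regions and a set $X^*$ of $O(\Lambda^3(G+Q))$ goods with the following property: every good that is unavailable to some team after $g_1$ lies in $X^*$ or in a region of $\mathcal H$.
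\end{prp}

Fix an optimal allocation $(O_1,\dots,O_n)$. We may assume that it allocates every good. A good \emph{belongs} to the team whose member receives it. For $X\subseteq M$ put $\val(X)=\sum_iv_i(O_i\cap X)$. This function is subadditive, and $\val(M)=\OPT$. We use the argument of \cite{DNS} in the following form.

\begin{lemma}\label{simple}
If the goods of $X$ belong to at most $\gamma$ teams and lie in at most $\kappa$ regions, then $\val(X)\le2V\sqrt{\gamma\kappa|X|}$.
\end{lemma}

\begin{proof}
Consider the $x$ goods of $X$ that belong to team $g$ and lie in region $Y$. At most $\sqrt x$ members hold more than $\sqrt x$ of them, and each such member values them at most $w_g(Y)\le V$. The value of every other member is at most the sum of her values for her single goods. These single goods can be arranged into $\lfloor\sqrt x\rfloor$ simple allocations, each worth at most $V$. So the $x$ goods contribute at most $2V\sqrt x$. Now sum over the pairs $(g,Y)$ and apply the Cauchy--Schwarz inequality.
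\end{proof}

\begin{thm}\label{loss}
The efficiency loss of the mechanism is
\[
O\Big(\Lambda\big(\beta+m/Q+\sqrt{Gm/K}\,\big)+\Lambda^{3/2}\sqrt{GK(G+Q)}\Big).
\]
\end{thm}

\begin{proof}
Split the goods into four sets, placing each good in the first set that applies.

\emph{Goods that belong to teams before $g_1$.} A member of such a team values $M$ at most $KV_g\le KV/D$. There are at most $\beta G$ bidders, so these goods contribute at most $V$.

\emph{Goods in the regions of $H_0\cup\mathcal H$.} There are $O(\Lambda)$ such regions, with $O(\Lambda m/K)$ goods in all. By Lemma \ref{simple} they contribute $O(\Lambda V\sqrt{Gm/K})$.

\emph{Goods that are unavailable to the team they belong to.} Apply Proposition \ref{blocked} and Lemma \ref{simple} with $\kappa=K$. For the goods of team $g_1$ take $\gamma=1$, which gives $O(V\sqrt{\Lambda GKQ})$. The other goods lie in $X^*$. For them take $\gamma=G$, which gives $O(\Lambda^{3/2}V\sqrt{GK(G+Q)})$.

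\emph{The remaining goods.} The regions outside $H_0$ are covered by $O(\Lambda)$ disjoint zones that avoid $H_0$ (Lemma \ref{zones} in the appendix). Hence the remaining goods of bidder $i$ can be split into $O(\Lambda)+|O_i|/Q$ pieces, each of at most $Q$ goods and inside one such zone. If $i$ is in team $g$, each piece $S$ lies in $F_g$, and so
\[
v_i(S)\le w_g(S)\le u_g(H_0)+p_g|S|\log Q.
\]
A team has $O(\Lambda\beta+m/Q)$ pieces. By Proposition \ref{market}, the remaining goods contribute at most
\[
O(\Lambda\beta+m/Q)\sum_gu_g(H_0)+\frac{m\Lambda}{Q}\max_gA_g
=O\big(\Lambda(\beta+m/Q)W\big).
\]

Add the four bounds and use $V\le4W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha=(nm)^{2/7}$. If $\alpha\ge\min\{n,\sqrt m\}$, use the mechanism of Example \ref{exDNS}. Otherwise $\alpha<n<m^{3/4}$. Take
\[
\beta=\lceil\alpha\rceil,\qquad Q=\lceil m/\alpha\rceil,
\]
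and let $K$ be the smallest power of two that is at least $\max\{2,\sqrt\alpha\}$. Then $G=O(n/\alpha)=O(Q)$ and $\Lambda=O(\log m)$. Both $Gm/K$ and $GKQ$ are $O(nm/\alpha^{3/2})=O(\alpha^2)$. The claim follows from Theorems \ref{equilibrium} and \ref{loss}.
\end{proof}

\section{Maximal-in-Range Mechanisms}

The bundling equilibria of \cite{HKMT,HM} and the nearly truth telling equilibria of \cite{RS} maximize welfare over a fixed set of alternatives. The limits of this approach are given by the following result.

\begin{thm}[Qiu and Weinberg \cite{QW}]\label{QWthm}
Let $k=\Omega(\log m)$ and $n=\Omega(\sqrt{m/k})$. Every maximal-in-range mechanism for submodular bidders that uses at most $2^k$ bits of communication has efficiency loss $\Omega\big(\sqrt{m/(k\log(m/k))}\,\big)$.
\end{thm}

Substituting $n=\lceil\sqrt m\rceil$ in Theorems \ref{main} and \ref{QWthm} gives a separation.

\begin{corollary}
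Consider $\lceil\sqrt m\rceil$ bidders with submodular, XOS or subadditive valuations. A deterministic mechanism with polynomial communication attains efficiency loss $O(m^{3/7}\log^{3/2}m)$ in ex-post equilibrium. Every maximal-in-range mechanism with polynomial communication has loss $\Omega(\sqrt m/\log m)$. To match the former loss, a maximal-in-range mechanism needs $2^{\Omega(m^{1/7}/\log^4m)}$ bits.
\end{corollary}

There is no conflict with the lower bound of \cite{DV} for value queries. Our bidders report a best bundle of each size within a given set, which is more than value queries reveal. We also do not claim that the prescribed strategies are dominant in the protocol.

The restriction on $n$ comes from the fixed teams. A team makes only one purchase, so teams must be small. Only one team is guaranteed a prize, so teams must be few. Up to logarithmic factors, the two demands can be met at a loss below $\min\{n,\sqrt m\}$ exactly when $m^{2/5}<n<m^{3/4}$. Whether the exponent $1/2$ can be beaten for every number of bidders remains open.

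\section{Appendix -- Proofs}

Throughout, $t$ is the top-ranked team and $E$ is the set of the three top-ranked teams. Their levels are $L\ge L_2\ge L_3$. We write $z$ for the last team whose level is at least $L-1$. By the ranking rule, every team after $t$ has level below $L$.

\subsection{Preliminary Observations}

\begin{lemma}\label{zones}
(a) The regions outside a set $H$ are covered by at most $1+|H|\log K$ disjoint zones that avoid $H$.

(b) A reservation is a union of at most $6(1+\log K)$ bundles $B_g(Z)$.
\end{lemma}

\begin{proof}
(a) Take the maximal zones that avoid $H$. If $H$ is empty there is one. Otherwise each is a child of an internal node on a path from the root to a region of $H$, and each such node has at most one child that avoids $H$.

(b) A set of at most five regions meets at most five zones at each depth of the tree. So $Z_g(H)$ is among the six best zones at its depth, where zones are ordered by $s_g$ and then by the fixed order.
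\end{proof}

The next lemma is the reason for the convex price $\varphi$. A team that demands many goods in a zone must have a large surplus there.

\begin{lemma}\label{convex}
Let $Z$ and $Z'$ be zones and let $S=B_g(Z')$. Then
\[
p_g\big(|S\cap Z|-1\big)\le2s_g(Z).
\]
\end{lemma}

\begin{proof}
We may assume $|S\cap Z|\ge2$. Choose $T\subseteq S\cap Z$ with $|T|=\lfloor|S\cap Z|/2\rfloor$. Since $|S|\ge2|T|$, we have $\lfloor\log|S|\rfloor\ge\lfloor\log|T|\rfloor+1$. By subadditivity and the optimality of $S$,
\begin{align*}
w_g(T)&\ge w_g(S)-w_g(S\setminus T)\ge p_g\big(\varphi(|S|)-\varphi(|S|-|T|)\big)\\
&\ge p_g|T|\lfloor\log|S|\rfloor\ge p_g\varphi(|T|)+p_g|T|.
\end{align*}
As $T\subseteq Z\cap F_g$ and $|T|\le Q$, it follows that $s_g(Z)\ge p_g|T|$.
\end{proof}

We will use three facts about prizes without further comment.

\begin{itemize}
\item A team that takes a prize at price $2^k$ has level at least $k$. Every prize costs at least $2^{\lambda_1-1}$, so every team that takes a prize has level at least $L-1$.
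\item A team of type 1, 2 or 3 faces one price for all regions. If it takes a prize, it takes its favorite.
\item A team $g$ of type 0 that takes a prize takes $Y_g$ or $Y'_g$. It takes $Y_a$ only if $Y_a=Y_g$.
\end{itemize}

\subsection{Proof of Theorem \ref{equilibrium}}

\subsubsection{Disjointness}

\begin{lemma}\label{zero}
Let $g$ have type 0 and first rival $a$. No team other than $g$ and $a$ takes a prize. If $a$ takes a prize, it takes $Y_a$.
\end{lemma}

\begin{proof}
Every other team has level at most $\ell_a-2\le L-2$, so it takes no prize. It remains to check that $a$ does not have type 0. If the first rival of $a$ is $g$, then it is before $a$. Otherwise the first rival of $a$ is the second rival of $g$. The third rival of $g$ is at most one level below that team, so the first two rivals of $a$ are at most one level apart. Either case excludes type 0.
\end{proof}

\begin{lemma}\label{twoprizes}
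No two teams take the same prize.
\end{lemma}

\begin{proof}
Suppose that teams $x<y$ take the same prize. Since $\ell_y\ge L-1$, team $x$ does not have type 3. If $x$ has type 0, then by Lemma \ref{zero} $y$ is its first rival and the prize is $Y_y$. So in every case $x$ pays at least $2^{\lambda_1+1}$, where $\lambda_1\ge\ell_y\ge L-1$ is the level of its first rival. It follows that $x=t$ and $\ell_y=L_2=L-1$.

The first rival of $y$ has level $L$, and $y$ pays at most $2^{L-1}$. So $y$ has type 3 and is offered the lower price. In particular $y$ is the last team of level $L-1$. It is therefore ranked second, and it is the first rival of $x$.

Team $x$ pays at most $2^L$, so it does not have type 1. Its first rival is after it, and hence $L_3\le L-3$. The second rival of $y$ has level $L_3$, so the lower price is offered to $y$ because $x$ yields.

In the situation of Definition \ref{yield} all levels are the actual ones, so $x$ actually has type 0. It takes $Y_y$, which forces $Y_y=Y_x$. Thus that situation is the actual one, and $x$ does not take $Y_x$. This is a contradiction.
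\end{proof}

\begin{lemma}\label{holes}
If team $x$ takes a prize, that region lies in $H_g$ for every $g\ne x$.
\end{lemma}

\begin{proof}
If $g$ has type 0, this is Lemma \ref{zero}. Assume that it does not. Let $\lambda$ and $\mu$ be the levels of the first rivals of $x$ and of $g$.

Suppose that $x$ has type 0, 1 or 2. For types 1 and 2 we have $\ell_x>\lambda$. For type 0 we have $\ell_x\ge\lambda$, and only one other team has level above $\lambda-2$. So $x$ is ranked first or second, and it is one of the first two rivals of $g$. Hence $Y_x,Y'_x\in H_g$.

Suppose that $x$ has type 3, so that it takes $Y_x$. Then $\ell_x\ge L-1$, and every team after $x$ has level below $\lambda-1$.

If $\mu\ge\lambda$, then $x$ is the last team other than $g$ with level at least $\mu-1$. So $Y_x\in H_g$.

If $\mu<\lambda$, then $\lambda-1\le\ell_x\le\mu\le\lambda-1$. So $x$ is the last team other than $g$ with level $\mu$, that is, the first rival of $g$. Again $Y_x\in H_g$.
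\end{proof}

By Lemma \ref{twoprizes}, prizes are disjoint from each other. By Lemma \ref{holes}, they are disjoint from the market purchases of other teams.

Now let teams $j<g$ both buy on the market. Then $u_j(\emptyset)\ge u_j(H_j)\ge f_j$, and $f_j\ge2^{\ell_i}/D$ for every $i\ne j$. So the reservation of $j$ has not expired at $g$. The purchase of $j$ lies in that reservation, and the purchase of $g$ lies in $F_g$. Hence they are disjoint.

\subsubsection{Communication and incentives}

The teams speak in order. When it is the turn of team $g$, the set $F_g$ is determined by the board. Each member writes:
\begin{itemize}
\item her values for the $m$ single goods and the $K$ regions;
\item for each zone $Z$ and each $s\le Q$, a most valuable subset of $Z\cap F_g$ with at most $s$ goods, and its value.
\end{itemize}
This is $O(KQ(m+b))$ bits per bidder.

Market prices depend only on the size of a bundle and are nondecreasing in it. So these messages determine the values of $w_g$ on regions and a maximizer $B_g(Z)$ for each zone. They also determine $U_g$ and $U_g^{-i}$ for any menu of the form above. Thus the board determines all reservations, menus, choices and payments.

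The menu of $g$ is built from the following data:
\begin{itemize}
\item $F_g$, $p_g$ and the functions $u_j$ for $j<g$;
\item the levels and top regions of the other teams;
\item whether its first rival yields.
\end{itemize}
None of these depends on the valuations in team $g$, so Proposition \ref{teams} applies. A bidder speaks only once, and any message she may send is prescribed for some valuation. A deviation therefore has the same outcome as a misreport, and it is not profitable. \qed

\subsection{Proof of Propositions \ref{prize} and \ref{market}}

Let $W_g$ be the value of team $g$ for the bundle it takes, so that $W=\sum_gW_g$. Let $H^*=\bigcup_gH_g$.

Consider the teams other than $z$ and the two top-ranked teams. Their holes all lie among five regions: the top two regions of each of the two top-ranked teams, and $Y_z$. Each of the at most three remaining teams has at most five holes. So $|H^*|\le20$.

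Every team does at least as well as with its best market option. Hence
\begin{equation}\label{basic}
u_g(H^*)\le u_g(H_g)\le W_g+f_g.
\end{equation}

\begin{lemma}\label{accumulate}
Let $1\le k\le4$ and $1\le x\le G+1$. Suppose that every team $j<x$ outside $E$ has type less than $k$. Then there is a set $H\supseteq H^*$ with $|H|\le20k$ and
\[
\sum_{j<x,\ j\notin E}u_j(H)\le W+(2\cdot20^{k-1}+1)2^L.
\]
\end{lemma}

\begin{proof}
Put $\theta=20^{k-1}2^L$ and
\[
\rho_j=\min_{|H|\le20(k-1)}\ \sum_{i<j,\ i\notin E}u_i(H).
\]
Let $j<x$ be outside $E$. Its rivals are exactly the teams of $E$. If its type is positive, then $R_j\ge\rho_j$, because $R_j$ is a minimum of the same sum over no more sets. So in all cases
\[
f_j\le\max\{2^L/D,\ \theta-\rho_j\}.
\]

Let $s\le x$ be the largest index with $\rho_s<\theta$. It exists since $\rho_1=0$. Let $H'$ attain $\rho_s$, and put $H=H'\cup H^*$.

The terms with $j<s$ sum to at most $\rho_s<\theta$. To the other terms apply (\ref{basic}). The fee is at most $\theta$ for $j=s$, and at most $2^L/D$ for $j>s$. Since $G\le D$, the total is at most $W+2\theta+2^L$.
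\end{proof}

\begin{lemma}\label{compensate}
Let team $x$ have type $k\ge1$. Suppose that:
\begin{enumerate}
\item its first rival has level at least $L-2$;
\item its price for a prize is between $2^{L-1}$ and $V_x$;
\item every team before $x$ and outside $E$ has type less than $k$.
\end{enumerate}
Then $W\ge2^{L-1}$.
\end{lemma}

\begin{proof}
The prize $Y_x$ gives $x$ nonnegative utility, so $x$ takes a prize or buys on the market. If it takes a prize, then $W_x\ge2^{L-1}$.

Suppose that it buys on the market, so that $W_x\ge f_x$. Every team of $E$ other than $x$ is a rival of $x$. So the sum that defines $R_x$ is part of the sum in Lemma \ref{accumulate}, and
\[
W\ge f_x\ge20^k2^{L-2}-W-(2\cdot20^{k-1}+1)2^L\ge2\cdot2^L-W.
\]
Thus $W\ge2^L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prize}]
Since $2^L\le V<2^{L+1}$, it suffices to show $W\ge2^{L-1}$. If $t$ is offered $Y_t$ at a price of at most $2^{L-1}$, its utility is at least $2^{L-1}$ and we are done. So assume that this price is at least $2^L$.

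The rivals of a team outside $E$ have levels $L,L_2,L_3$, and its first rival is $t$. This gives two facts about teams outside $E$.

\begin{itemize}
\item[(i)] If $L_2\ge L-1$, those before $t$ have type 1, and those between $t$ and $z$ have type 2.
\item[(ii)] If $L_2=L-2$ and $L_3\ge L-3$, those before $t$ have type 0.
\end{itemize}

We distinguish cases by the type of $t$, whose first two rivals have levels $L_2$ and $L_3$.

\emph{Type 3.} The price is at most $2^{L_2}$. So $L_2=L$ and the price is $2^L$. By (i), Lemma \ref{compensate} applies with $x=t$.

\emph{Type 2.} The price is $2^{L_2+1}$, so $L_2\ge L-1$. If $L_2=L-1$, then by (i) Lemma \ref{compensate} applies with $x=t$. The case $L_2=L$ remains; call it case A.

\emph{Type 1.} The price is $2^{L_2+2}$, and $L_3\ge L_2-1$. The first rival is after $t$, so $L_2$ is $L-2$ or $L-1$. If $L_2=L-2$, then by (ii) Lemma \ref{compensate} applies with $x=t$. The case $L_2=L-1$ remains; call it case B.

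\emph{Type 0.} Again $L_2\le L-1$. A price of at least $2^L$ forces $L_2=L-1$, and forces $Y_t$ to be the favorite of the first rival of $t$. If $t$ takes a prize, it pays at least $2^{L-1}$ and we are done. The case in which it takes no prize remains; call it case C.

In each of the cases A, B and C, team $t$ does not have type 3 and $L_2\ge L-1$. So some team after $t$ has level at least $L-1$. Hence $z$ is after $t$ and has level $L-1$. Its first rival is $t$, and it has type 3. We check that its price is $2^{L-1}$.

\begin{itemize}
\item In case A the second rival of $z$ has level $L$.
\item In case B the second rival of $z$ has level at least $L_3\ge L-2$.
\item In case C, $z$ is the first rival of $t$, so $Y_z=Y_t$. Also $L_3\le L-3$. The situation of Definition \ref{yield} is the actual one, so $t$ yields to $z$.
\end{itemize}

Since $V_z\ge2^{L-1}$, fact (i) shows that Lemma \ref{compensate} applies with $x=z$ and $k=3$.
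\end{proof}

\begin{proof}[Proof of Proposition \ref{market}]
Apply Lemma \ref{accumulate} with $k=4$ and $x=G+1$, and let $H_0$ be the resulting set. Each of the three teams $j\in E$ has $u_j(H_0)\le W_j+20^32^L$, by (\ref{basic}). So $\sum_gu_g(H_0)=O(W+2^L)$, which is $O(W)$ by Proposition \ref{prize}. Finally, $A_g\le V+\sum_ju_j(H_0)$ because $|H_0|\le80$.
\end{proof}

\subsection{Proof of Proposition \ref{blocked}}

By Lemma \ref{zones}(b), every reservation has $O(\Lambda Q)$ goods. This gives the claim about $g_1$.

Let $g_0\le g_1$ be the first team with $V_{g_0}\ge V/(2KD^2)$. For $j<g_0$,
\[
u_j(\emptyset)\le w_j(M)\le KV_j<\frac{V}{2D^2}\le\frac{V_{g_1}}{2D}<\frac{2^{\ell_{g_1}}}{D}.
\]
So the reservation of $j$ has expired at every team after $g_1$. It is therefore enough to cover the reservations of the teams $j\ge g_0$. Put the reservation of $g_0$ into $X^*$.

The numbers $A_j$ are nondecreasing in $j$. For $j>g_0$ they satisfy
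\[
V/(2KD^2)\le A_j\le V+GKV.
\]
So the teams after $g_0$ split into $O(\Lambda)$ consecutive \emph{phases}, in each of which $A_j\in[x,2x)$ for some $x>0$.

Fix a phase and let $y$ be its last team. Put the reservation of $y$ into $X^*$. By the definition of $A_y$, there is a set $H$ of at most $80$ regions with
\[
\sum_{j<y}u_j(H)<2x.
\]
Put these regions into $\mathcal H$. Put into $X^*$ all goods outside them that are reserved by the other teams of the phase.

Let $j$ be one of these teams, so that $p_j\ge x/Q$. Its reservation consists of $O(\Lambda)$ bundles. The regions outside $H$ are covered by $O(\Lambda)$ zones that avoid $H$. By Lemma \ref{convex}, each bundle has at most $1+2Qu_j(H)/x$ goods in each of these zones. Summing over $j$, a phase with $r$ teams adds $O(\Lambda^2(r+Q))$ goods to $X^*$.

Summing over the phases gives $|X^*|=O(\Lambda^2G+\Lambda^3Q)$ and $|\mathcal H|=O(\Lambda)$. \qed

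\begin{thebibliography}{99}

\bibitem{AKS}
S.~Assadi, T.~Kesselheim, and S.~Singla, \emph{Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier}, SODA, 2021.

\bibitem{AKSW}
S.~Assadi, H.~Khandeparkar, R.~R. Saxena, and S.~M. Weinberg, \emph{Separating the communication complexity of truthful and non-truthful combinatorial auctions}, STOC, 2020.

\bibitem{BGN}
Y.~Bartal, R.~Gonen, and N.~Nisan, \emph{Incentive compatible multi unit combinatorial auctions}, TARK, 2003.

\bibitem{Dob}
S.~Dobzinski, \emph{Computational efficiency requires simple taxation}, FOCS, 2016.

\bibitem{DNS06}
S.~Dobzinski, N.~Nisan, and M.~Schapira, \emph{Truthful randomized mechanisms for combinatorial auctions}, STOC, 2006.

\bibitem{DNS}
S.~Dobzinski, N.~Nisan, and M.~Schapira, \emph{Approximation algorithms for combinatorial auctions with complement-free bidders}, Mathematics of Operations Research \textbf{35} (2010), 1--13.

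\bibitem{DRV}
S.~Dobzinski, S.~Ron, and J.~Vondr\'ak, \emph{On the hardness of dominant strategy mechanism design}, STOC, 2022.

\bibitem{DV}
S.~Dobzinski and J.~Vondr\'ak, \emph{Impossibility results for truthful combinatorial auctions with submodular valuations}, Journal of the ACM \textbf{63} (2016), 5:1--5:19.

\bibitem{Feige}
U.~Feige, \emph{On maximizing welfare when utility functions are subadditive}, SIAM Journal on Computing \textbf{39} (2009), 122--142.

\bibitem{HKMT}
R.~Holzman, N.~Kfir-Dahav, D.~Monderer, and M.~Tennenholtz, \emph{Bundling equilibrium in combinatorial auctions}, Games and Economic Behavior \textbf{47} (2004), 104--123.

\bibitem{HM}
R.~Holzman and D.~Monderer, \emph{Characterization of ex post equilibrium in the VCG combinatorial auctions}, Games and Economic Behavior \textbf{47} (2004), 87--103.

\bibitem{NR}
N.~Nisan and A.~Ronen, \emph{Computationally feasible VCG mechanisms}, Journal of Artificial Intelligence Research \textbf{29} (2007), 19--47.

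\bibitem{NS}
N.~Nisan and I.~Segal, \emph{The communication requirements of efficient allocations and supporting prices}, Journal of Economic Theory \textbf{129} (2006), 192--224.

\bibitem{Qiu}
F.~V. Qiu, \emph{The hardness of dominant strategy mechanism design, revisited}, arXiv:2610.06773, 2026.

\bibitem{QW}
F.~V. Qiu and S.~M. Weinberg, \emph{Settling the communication complexity of VCG-based mechanisms for all approximation guarantees}, STOC, 2024; arXiv:2404.00831.

\bibitem{RTWZ}
S.~Ron, C.~Thomas, S.~M. Weinberg, and Q.~Zhang, \emph{Communication separations for truthful auctions: Breaking the two-player barrier}, FOCS, 2024; arXiv:2409.08241.

\bibitem{RS}
R.~Rozen and R.~Smorodinsky, \emph{Ex-post equilibrium and VCG mechanisms}, arXiv:1211.3293, 2012.

\bibitem{RuS}
A.~Rubinstein and S.~Singla, \emph{Improved combinatorial auctions with and without samples}, arXiv:2610.17517, 2026.

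\end{thebibliography}
\end{document}
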